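# Convex hypersurfaces without elliptic closed characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ekeland conjectured that every compact convex hypersurface in $\mathbb R^{2n}$ carries an elliptic closed characteristic. We disprove this in the classes $C^2$ and $C^3$. For every $\alpha<1$ there is a positively curved $C^{3,\alpha}$ hypersurface in $\mathbb R^4$ all of whose closed characteristics are hyperbolic. In class $C^2$ such hypersurfaces exist for every $n\ge2$, and the constant $\sqrt2$ in Ekeland's pinching theorem is optimal. The $C^\infty$ case remains open.

## 1. Introduction

Following [LZ], let $\mathcal H(2n)$ be the set of compact $C^2$ hypersurfaces in $\mathbb R^{2n}$ that bound a convex neighbourhood of $0$ and have nowhere vanishing Gaussian curvature. A *closed characteristic* on $\Sigma\in\mathcal H(2n)$ is a periodic orbit of a Hamiltonian having $\Sigma$ as a regular level. Its *multipliers* are the $2n-2$ eigenvalues of the linearized return map. It is *elliptic* if they all lie on the unit circle, and *hyperbolic* if none does.

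**Conjecture** (Ekeland [E2]; Conjecture 1 in [LO]). *Every $\Sigma\in\mathcal H(2n)$ carries an elliptic closed characteristic.*

Some authors work with $C^3$ hypersurfaces instead, for example [W].

Let $j_\Sigma$ be the gauge function of $\Sigma$. Call $\Sigma$ *$c$-pinched* if the eigenvalues of $D^2(j_\Sigma^2)$ on $\Sigma$ all lie in one interval $[\mu,c^2\mu]$. The conjecture was known in three cases:

- $\Sigma$ is $c$-pinched with $c<\sqrt2$ (Ekeland [E1]).
- $\Sigma=-\Sigma$ (Dell'Antonio, D'Onofrio and Ekeland [DDE]). Abreu and Macarini [AM] extended this to dynamically convex contact forms with a cyclic symmetry in the Hopf action.
- $\Sigma$ has finitely many closed characteristics (Long and Zhu [LZ]). Then at least two are elliptic (Hu and Ou [HO]), and at least three if $n=3$ and $\Sigma$ is nondegenerate (Liu and Ou [LO]).

For smooth contact forms on $S^3$, Shibata [S] recently proved that the simple orbits cannot all be *negative* hyperbolic. To my knowledge, no convex hypersurface without an elliptic closed characteristic was known.

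**Theorem A.** *Let $0<\alpha<1$. There is $\Sigma\in\mathcal H(4)$ of class $C^{3,\alpha}$ all of whose closed characteristics are hyperbolic. For every even $n$ there is $\Sigma\in\mathcal H(2n)$ of class $C^{3,\alpha}$ with no elliptic closed characteristic.*

**Theorem B.** *Let $n\ge2$.*

1. *There is $\Sigma\in\mathcal H(2n)$ all of whose closed characteristics are hyperbolic.*
2. *For every $c>\sqrt2$ there is a $c$-pinched $\Sigma\in\mathcal H(2n)$ with no elliptic closed characteristic.*

*In both cases $\Sigma$ can be chosen invariant under complex conjugation.*

Thus one antisymplectic involution does not force an elliptic orbit, whereas the pair $z\mapsto\pm\bar z$ does, by [DDE]. I do not settle the conjecture in class $C^4$ or smoother, nor in class $C^3$ for odd $n$.

**Context and outline.** In dimension four, a nondegenerate orbit of odd Conley–Zehnder index is elliptic or negative hyperbolic. Frauenfelder and Moreno [FM] obtain stable orbits by excluding the second alternative. They factor the monodromy of a symmetric orbit into a *real couple* of half-period maps. If one half is $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, the orbit is negative hyperbolic exactly when $ad<0$. A second symmetry, such as the one supplied by the Levi-Civita double cover, forces $a=d$.

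With only one symmetry nothing protects the sign of $ad$, and Lemma 4 uses this to keep the examples of Theorem B invariant under conjugation. We prove Theorem B (§§5–6) by moving multipliers off the unit circle orbit by orbit, at a summable cost in convexity. For Theorem A (§§3–4) we descend from a double cover on which the derivatives are positive matrices. The return maps below are then positive up to sign, and the sign allows negative hyperbolic orbits to replace the elliptic ones.

Several ingredients are borrowed. The slow-down and quotient of a toral automorphism are due to Katok [K]. Blowing up and gluing along saddle connections follows Przytycki [P], Berger–Turaev [BT] and Berger [B]. Nested periodic discs come from Bowen–Franks [BF] and Franks–Young [FY]. The cone argument in §4 is that of linked twist maps [BE], and the perturbation in §6 is a variant of Franks' lemma [F].

## 2. Conventions

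Identify $\mathbb R^{2m}=\mathbb C^m$, let $J$ be multiplication by $i$, and put $\omega(u,v)=\langle Ju,v\rangle$. On $\mathbb C$ put $I=\pi|z|^2$ and $\varphi=\arg z/2\pi$, so that $\omega=dI\wedge d\varphi$.

Hamiltonians $h(t,z)$ are 1-periodic in $t$, and $\phi_h^t$ is the flow of $\dot z=J\nabla h$. Periodic orbits have integer periods. Put
$$\mathsf Sh=\tfrac1{2\pi}D_z^2h .$$
Inequalities between $\mathsf Sh$ and numbers refer to all its eigenvalues. If a radial Hamiltonian on $\mathbb C$ rotates the circle of radius $r$ at a *rate* of $\nu(r)$ turns per unit time, then
$$\operatorname{spec}\mathsf Sh=\{\nu,\ \nu+r\nu'\}.\tag{1}$$

The *suspension* of $h$ is $F(z_0,z)=I(z_0)+h(\varphi(z_0),z)$. Along its flow, $\varphi(z_0)$ increases at unit speed. So closed characteristics in the part $z_0\neq0$ of a level set correspond to periodic orbits of $h$, with the same multipliers.

Suppose $h=\sum\theta_jI(z_j)+g$, where $\theta_j>0$ and $g$ is $C^2$ with compact support. For large $R$, the function $F$ is defined near the whole level $\{F=R\}$, because there $|z_0|$ has order $\sqrt R$ on the support of $g$. On this level
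$$\tfrac1{2\pi}D^2F=\mathrm{Id}\oplus\mathsf Sh+O(R^{-1/2}).\tag{2}$$
Hence the level lies in $\mathcal H(2m+2)$ if $\mathsf Sh>0$ and $R$ is large.

We use Moser's theorem [M] in its standard relative forms. A diffeomorphism between connected oriented surfaces of equal area, which preserves area near the boundary, can be isotoped away from the boundary to preserve area. A compactly supported isotopy between area-preserving maps can likewise be made area-preserving.

## 3. Filling a disc

Let $\mathbb D=\{I\le1\}$. Fix a smooth function $W$ on $\mathbb C$ with
$$W=(1-I)\sin2\pi\varphi\qquad\text{for }I\ge\tfrac12 .$$
Its flow preserves $\partial\mathbb D$, where the only periodic points are two hyperbolic fixed points.

**Proposition 1.** *Let $0<\alpha<1$. There are $C^{3,\alpha}$ Hamiltonians $G_\lambda=G_0+\lambda W_1$ on $\mathbb D$, with $W_1$ smooth, such that:*

- *$G_\lambda=\lambda W$ on a fixed neighbourhood of $\partial\mathbb D$;*
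- *for all small $\lambda>0$, every periodic orbit of $G_\lambda$ is hyperbolic.*

### 3.1. The pillowcase

Call the four fixed points of $-\mathrm{id}$ on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ *corners*. Take linear coordinates $\xi+i\zeta=re^{i\vartheta}$ centred at a corner. Then $p=\pi r^2/2$ and $u=\vartheta/\pi\in\mathbb R/\mathbb Z$ are coordinates on the quotient by $-\mathrm{id}$, and
$$d\xi\wedge d\zeta=dp\wedge du,\qquad \xi\zeta=\pi^{-1}p\sin2\pi u .$$
Replacing each corner of the quotient by the circle $p=0$ gives a sphere with four holes, denoted $\mathbb P$.

For any $c>0$, each of the substitutions
$$(p,u)=\big(c(1-I),\tfrac12-\varphi\big),\qquad (p,u)=\big(c(I-1),\tfrac12+\varphi\big)\tag{3}$$
turns $dp\wedge du$ into $c\,\omega$ and $\xi\zeta$ into $cW/\pi$. So a linear saddle flow with exponent $\Lambda$ at a corner can be identified with the flow of $\Lambda W/\pi$, on either side of $\partial\mathbb D$.

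The automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ fixes one corner and permutes the other three cyclically. In orthonormal eigencoordinates centred at the corners, it is the time-one map of a vector field $\Lambda(\xi,-\zeta)$.

To *slow it down* along an orbit of corners is to multiply this field by $\psi(p)$. Here $\psi$ is smooth, positive and nondecreasing, and equals $1$ outside a small neighbourhood of $p=0$. The resulting map descends to $\mathbb P$ and preserves the area form $d\xi\wedge d\zeta/\psi$.

**Lemma 2.** *After any such slow-downs, every periodic point in the interior of $\mathbb P$ is hyperbolic.*

*Proof.* Let $Q(v)=v_1^2-v_2^2$ in the eigencoordinates. The automorphism strictly increases $Q$ on nonzero vectors. Along the linearized slowed flow,
$$\dot Q=2\Lambda\big(\psi|v|^2+\pi\psi'\,(\xi v_1+\zeta v_2)^2\big)>0 .$$
So the return derivative, which is defined up to sign, strictly increases the Hermitian extension of $Q$. It therefore has no eigenvalue of modulus one. ∎

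### 3.2. Stages

Put $\kappa=\Lambda/\pi$ and $\mathsf w^t=\phi^t_{\kappa W}$. A *stage of order $N$ and area $\mu$* consists of a smooth area-preserving diffeomorphism $f$ of $\mathbb D$ and an embedding $e$ of a neighbourhood of $\mathbb D$ into $\operatorname{int}\mathbb D$, such that:

- $f=\mathsf w^1$ near $\partial\mathbb D$;
- $e^*\omega=(\mu/N)\omega$, and the *holes* $f^j(e\mathbb D)$, $0\le j<N$, are disjoint;
- $f^Ne=e\,\mathsf w^1$ near $\mathbb D$;
- every periodic point outside the interiors of the holes is hyperbolic.

**Stages of order 3 exist with any area $\mu\in(0,1)$.** Slow down at the three permuted corners, with $\psi=1/3$ near $p=0$. Attach three copies of $(\mathbb D,c\,\omega)$ by the second substitution in (3). The map extends smoothly, sending each copy to the next by $\mathsf w^{1/3}$.

The result is a disc, and by choice of $c$ the attached copies occupy the fraction $\mu$ of its area. Normalize the total area to one. By Moser's theorem we can identify this disc with $\mathbb D$, using the first substitution in (3) near the boundary. Lemma 2 gives the hyperbolicity condition.

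**Stages can be nested.** Alter a stage inside its open holes so that the return map $e^{-1}f^Ne$ becomes another stage $f'$, of order $N'$ and area $\mu'$. For example, replace $f$ by $f\circ(e\,\mathsf w^{-1}f'e^{-1})$. The result is a stage of order $NN'$ and area $\mu\mu'$.

Hence for every power $N$ of $3$ there is a stage $f$ of order $N$ and area $10^{-4}$. Put $s=1/(100\sqrt N)$, and fix $N$ so large that
$$N^{-1}s^{-1-\alpha}=100^{1+\alpha}N^{(\alpha-1)/2}<1.\tag{4}$$

### 3.3. Moving the holes rigidly

Put $e_j=f^je\,\mathsf w^{-j/N}$ for $j\in\mathbb Z/N$, so that $fe_j=e_{j+1}\mathsf w^{1/N}$. By the disc theorem and Moser's theorem, we may conjugate $f$ by a compactly supported area-preserving map so that $e_j(z)=c_j+sz$. We take the $c_j$ in a square grid about $0$ whose mesh is ten times the radius of a hole. This grid fits well inside $\mathbb D$.

Every framed braid on these discs is realized by a motion in which they move rigidly and stay disjoint. Indeed, framed braids are generated by full turns of single discs and exchanges of neighbouring discs, and there is room for both.

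Such a motion, stationary near its ends and inducing $j\mapsto j+1$, is described by a smooth $N$-periodic family
$$\Psi_t(z)=c(t)+s\,b(t)z,\qquad |b(t)|=1,\qquad \Psi_j=e_j .$$
Using cutoffs, choose a smooth 1-periodic Hamiltonian $G$, equal to $\kappa W$ near $\partial\mathbb D$, with
$$\phi_G^t\,\Psi_j=\Psi_{t+j}\,\mathsf w^{t/N}\quad\text{near }\mathbb D.\tag{5}$$

Then $(\phi_G^1)^{-1}f$ is the identity near the holes and near $\partial\mathbb D$. The mapping class group of the holed disc relative to its boundary is the pure framed braid group. Changing the motion by a pure framed braid multiplies the class of $(\phi_G^1)^{-1}f$ by the corresponding element. So we can choose the motion to make this class trivial.

By Moser's theorem, $(\phi_G^1)^{-1}f$ is then the endpoint of an area-preserving isotopy supported away from the holes and the boundary. This isotopy is Hamiltonian on $\mathbb D$, and we take it stationary near $t=0,1$. Composing with it, we obtain $\phi_G^1=f$ while keeping (5).

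### 3.4. The infinite nesting

Put $g=G-\kappa W$. For a function $k$ compactly supported in $S^1\times\operatorname{int}\mathbb D$, define
$$(\mathcal Rk)\big(t\bmod1,\Psi_t(z)\big)=\frac{s^2}N\,k(t/N,z),\qquad t\in\mathbb R/N\mathbb Z,$$
and let $\mathcal Rk=0$ elsewhere. By (5), the return map of $G+\mathcal Rk$ to the hole $e_0\mathbb D$ is $\phi^1_{\kappa W+k}$. Set
$$G_\infty=\kappa W+\sum_{l\ge0}\mathcal R^lg .$$

On its support, $\mathcal R^lg$ equals $(s^2/N)^l\,g\big(t/N^l,(\Psi^{(l)}_t)^{-1}z\big)$, where
$$\Psi_t^{(l)}(z)=\Psi_t\Psi_{t/N}\cdots\Psi_{t/N^{l-1}}(z)=c^{(l)}(t)+s^lb^{(l)}(t)z,\qquad |b^{(l)}|=1 .$$
Each derivative of $b^{(l)}$ and $c^{(l)}$ is bounded independently of $l$, since $\sum N^{-l}$ and $\sum s^l$ converge. Therefore
$$\|\mathcal R^lg\|_{C^r}\le C_r\,(s^{2-r}/N)^l$$
for integers $r$, and by interpolation for $r=3+\alpha$. By (4), $G_\infty$ is $C^{3,\alpha}$.

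By induction, $\kappa W+g+\dots+\mathcal R^{l-1}g$ generates a stage of order $N^l$. The remaining terms are supported inside the moving holes of that stage. A periodic point in those holes has period divisible by $N^l$. So every periodic point of $\phi^1_{G_\infty}$ lies outside the holes for some $l$, and is hyperbolic.

### 3.5. Flattening the boundary

Fix a small $p_0>0$. Let $\eta_0(I)$ be smooth, equal to $1-I$ for $I\le1-p_0$ and to $0$ for $I\ge1+p_0$, with $\eta_0''>0$ in between. Let $\chi$ rise from $0$ to $1$ on a compact subinterval of $(1-p_0,1+p_0)$, and put
$$\eta_\lambda=\eta_0+\kappa^{-1}\lambda\,\chi(I)(2-I).$$
For small $\lambda>0$ this function is convex, has negative derivative, and vanishes at $I=2$. On $\{I\le2\}$, take the Hamiltonian equal to $G_\infty$ for $I\le1-p_0$ and to $\kappa\eta_\lambda(I)\sin2\pi\varphi$ elsewhere.

The map $I\mapsto1-\eta_\lambda(I)$ identifies this larger disc with $\mathbb D$. It carries the new vector field to the old one multiplied by $|\eta_\lambda'|$.

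We take $p_0$ so small that old trajectories of duration one meeting $\{I\ge1-p_0\}$ stay in the collar where $G_\infty=\kappa W$ and (3) applies. The change in the time-one map is then exactly a slow-down at the fixed corner of the outermost pillowcase. By Lemma 2, all periodic points remain hyperbolic. Rescaling the disc to area one proves Proposition 1. ∎

## 4. Proof of Theorem A

We have no useful lower bound on the Hessian of $G_0$. We therefore place copies of it in discs that rotate fast enough to restore convexity, and make the dynamics outside these discs hyperbolic.

### 4.1. Two twists

Choose a positive integer $N_0$ with $\mathsf SG_0\ge-N_0$. Let $\Theta$ be the smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, with $\Theta'(x)$ proportional to $-e^{-1/(1-x^2)}$ in between. Then
$$\min(\Theta,1-\Theta)=o(|\Theta'|)\qquad\text{as }|x|\uparrow1.\tag{6}$$

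Define two even, compactly supported, autonomous Hamiltonians on the $w$-plane, with time-one maps $T_1$ and $T_2$:

- $K_1$ rotates circles about $0$ at the rate $-\frac12\Theta(\delta^{-1}\log|w|)$.
- $K_2$ rotates circles of radius $r$ about $\pm1$ at the rate $N_0\Theta\big(1+\ell^{-1}\log(r/r_1)\big)$.

By (1), we can fix $\ell$ so large that, for all small $\delta$ and $r_1$,
$$\mathsf SK_1\ge-\tfrac12,\qquad \mathsf SK_2\ge-\tfrac1{10}.\tag{7}$$
On the *cores* $r\le r_0:=r_1e^{-2\ell}$ we have $\mathsf SK_2=N_0$.

Pass to the quotient $\mathbb C^*/\pm1$. There $T_1$ is the identity outside the strip $|\log|w||<\delta$, and $T_2$ is the identity outside the annulus $\mathcal A=\{r_0\le r\le r_1\}$.

**Choice of $r_1$.** Write $w=1+re^{i\vartheta}$. Near $\mathcal A$ consider the line field spanned by
$$r\partial_r+k\,\partial_\vartheta,\qquad k=\chi\Big(\frac{\cos\vartheta}{r_1}\Big)\frac{\cos\vartheta+r}{\sin\vartheta},$$
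where $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. On the unit circle $\cos\vartheta=-r/2$, so near it this line field is tangent to the circles $|w|=\text{const}$. Also $|k|\le Cr_1$ and $|\partial_\vartheta k|\le C$, with $C$ independent of $r_1$.

Compare the slope of the image of a line under $DT_2$ with the slope of the field at the image point. The difference is
$$2\pi N_0\ell^{-1}\Theta'+k-k\circ T_2=2\pi N_0\ell^{-1}\Theta'+O\big(\min(r_1,\Theta,1-\Theta)\big).$$
By (6), we can fix $r_1$ so small that this is negative throughout the interior of $\mathcal A$. Thus $T_2$ turns the line field strictly clockwise there.

**Coordinates.** Near $\mathcal A$, let $x$ be an increasing affine function of $r$ with $\mathcal A=\{\frac18\le x\le\frac38\}$. Label the integral curves of the line field by a coordinate $y\in\mathbb R/\mathbb Z$, with $y=\pm(\frac14+\log|w|)$ near the two arcs in which the unit circle crosses $\mathcal A$.

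Using the identification $(x,y)\sim(-x,-y)$, extend these coordinates along the unit circle, keeping $y=\frac14+\log|w|$ and letting $x$ run once through $\mathbb R/\mathbb Z$. This identifies a neighbourhood of the union of $\mathcal A$ and the circle with a neighbourhood of $\{\frac18\le x\le\frac38\}\cup\{y=\frac14\}$ in $\mathbb P$.

**Choice of $\delta$.** In the coordinates $(\log|w|,\arg w)$, the curves $x=\text{const}$ have a smooth slope which is $\pi$-periodic in $\arg w$ and independent of $\delta$. The corresponding slope difference for $T_1$ is
$$-\pi\delta^{-1}\Theta'+O\big(\min(\Theta,1-\Theta)\big).$$
Fix $\delta\ll r_0$ so that this is positive in the open strip. Thus $T_1$ turns these curves strictly counterclockwise there.

Now $T_1$ preserves $y$, $T_2$ preserves $x$, and the two senses of turning are opposite. After replacing $x$ by $-x$ if necessary, we get
$$DT_1=\begin{pmatrix}a_1&b_1\\0&1\end{pmatrix},\qquad DT_2=\begin{pmatrix}1&0\\b_2&a_2\end{pmatrix},\qquad a_i>0,\quad b_i\ge0 .\tag{8}$$
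Moreover $b_1>0$ in the open strip, and $b_2>0$ in the interior of $\mathcal A$.

### 4.2. A convex model

Call the discs of radius $r_0/4$ about $1\pm r_0/2$, and their negatives, the *holes*. They lie in the cores and miss the strip. Write each of the first two as $c+s_0\mathbb D$ and put
$$P_\lambda(t,c+s_0z)=s_0^2\,G_\lambda(t,z).$$
Extend $P_\lambda$ evenly to the other two. The function $P_0$ extends by zero to the plane.

Choose smooth nondecreasing functions $\beta_1,\beta_2$ from $[0,1]$ onto $[0,1]$. Let $\beta_1'\le\frac32$ be supported in $(0,\frac34)$, and let $\beta_2'\le5$ be supported in $(\frac34,1)$. Put $T^t=\phi_{K_2}^{\beta_2(t)}\phi_{K_1}^{\beta_1(t)}$ and
$$H^0=\beta_1'K_1+\beta_2'\big(K_2+P_0(\beta_2,\cdot)\circ(T^t)^{-1}\big).$$

When $\beta_2'\ne0$, the map $T^t$ sends each hole isometrically into a core. So (7) and the choice of $N_0$ give $\mathsf SH^0\ge-\frac34$. Hence
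$$h^0(t,z)=I(z)+H^0(t,e^{-2\pi it}z)$$
satisfies $\mathsf Sh^0\ge\frac14$. It has the same time-one map as $H^0$. By (2), fix $R$ so large that the level $R$ of its suspension is a hypersurface $\Sigma_0\in\mathcal H(4)$.

### 4.3. A slow hyperbolic flow

Remove the open holes from $\{I\le R\}$, divide by $\pm1$, and blow up the origin as in §3.1. In this surface, as in $\mathbb P$, the complement of the coordinate neighbourhood from §4.1 consists of four annuli, each containing one boundary circle. So the coordinates extend to a diffeomorphism with $\mathbb P$, and we may prescribe it near the boundary circles, compatibly with orientations.

At each corner take eigencoordinates $(\xi,\zeta)$ for the linear field $(y,x)$, with $|d\xi\wedge d\zeta|=|dx\wedge dy|$. We prescribe:

- $w=\xi+i\zeta$ near the origin;
- the second substitution in (3), with $c=s_0^2$, at the two holes;
- $(p,u)=\big(\frac12(R-I),\frac12-2\varphi\big)$ at the outer boundary.

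The area form then lifts to $\pm\varrho\,dx\wedge dy$ on $\mathbb T^2$, where $\varrho$ is smooth, positive, and equal to $1$ near the corners.

Choose an open interval $\mathcal J$ centred at $\frac14$ such that $b_1>0$ when $y\in\pm\overline{\mathcal J}$, and $b_2>0$ when $x\in\pm\overline{\mathcal J}$. Choose a smooth, even, $\frac12$-periodic function $U$, equal to $x^2/2$ near $0$, with
$$U''>\|\nabla\log\varrho\|_\infty\,|U'|\qquad\text{outside }\pm\mathcal J .$$
To obtain it, let $U'$ grow fast enough from $0$ up to $\mathcal J$, and interpolate arbitrarily in $\mathcal J$. The vector field
$$V=\varrho^{-1}\big(U'(y),U'(x)\big)$$
has Hamiltonian $L=\pm(U(y)-U(x))$, and
$$\partial_yV_1>0\ \text{ if }y\notin\pm\mathcal J,\qquad \partial_xV_2>0\ \text{ if }x\notin\pm\mathcal J.\tag{9}$$

Regard $L$ as an even function of $w$. Near $0$ it is an indefinite quadratic form. Near each hole, $\varepsilon L$ joins smoothly to $P_{\varepsilon/\pi}$. Near $I=R$ it equals $(R-I)Z$, where $Z=\frac1{2\pi}\sin4\pi\varphi$.

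Let $\chi_1(I)$ be a cutoff equal to $1$ near $I=R$ and supported in that collar, away from the twists. Put
$$L_\varepsilon=\frac{\varepsilon L}{1+\varepsilon\chi_1Z},\qquad \sigma=\phi^1_{L_\varepsilon}.$$
The denominator will make the hypersurface smooth at $z_0=0$.

The difference $L_\varepsilon-\varepsilon L$ has order $\varepsilon^2$ and is homogeneous of degree two near its corner. So, uniformly on $\mathbb T^2$ minus the corners,
$$D\sigma=(s_{ij})=\mathrm{Id}+\varepsilon DV+O(\varepsilon^2).$$

**Lemma 3.** *For small $\varepsilon>0$, all periodic points of $T_2T_1\sigma$ in the interior of $\mathbb P$ are hyperbolic.*

*Proof.* This map is conjugate to $T_1\sigma T_2$. By (8), the off-diagonal entries of $D(T_1\sigma T_2)$ are
$$a_2(a_1s_{12}+b_1s_{22})\qquad\text{and}\qquad s_{21}+b_2s_{22}.$$
Let $(x,y)$ be the point at which $D\sigma$ is evaluated. If $y\notin\pm\mathcal J$, then $s_{12}>0$ by (9). If $y\in\pm\mathcal J$, then $b_1$ is bounded below by a positive constant, while $s_{12}=O(\varepsilon)$. So the first entry is positive. The same argument applies to the second entry, because $T_2$ preserves $x$.

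The diagonal entries are $a_1+b_1b_2+O(\varepsilon)$ and $a_2+O(\varepsilon)$, which are also positive. Every return derivative is therefore, up to sign, a matrix with positive entries and determinant one. Such a matrix has trace greater than $2$. ∎

### 4.4. The hypersurface

Let $M_\varepsilon$ equal $L_\varepsilon$ off the holes and $P_{\varepsilon/\pi}$ on them, and let $E_\varepsilon=\chi_1L_\varepsilon$. The isotopy
$$T^t\circ\phi_{E_\varepsilon}^{\,t-\beta_2(t)}\circ\phi_{M_\varepsilon}^{\,\beta_2(t)}$$
of $\{I\le R\}$ is generated by
$$H^\varepsilon=\beta_1'K_1+\beta_2'K_2+(1-\beta_2')E_\varepsilon+\beta_2'\,M_\varepsilon(\beta_2,\cdot)\circ\phi_{E_\varepsilon}^{\,\beta_2-t}\circ(T^t)^{-1}.$$
This Hamiltonian is $C^{3,\alpha}$. It equals $E_\varepsilon$ near $t=0,1$, so it is 1-periodic. It equals $L_\varepsilon$ on a fixed collar of $I=R$, and it tends to $H^0$ in $C^2$ as $\varepsilon\to0$.

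For small $\varepsilon>0$, all periodic points of its time-one map $T_2T_1\phi^1_{M_\varepsilon}$ in $\{I<R\}$ are hyperbolic. In the holes, $T_2T_1=\pm\mathrm{id}$, so Proposition 1 applies. At the origin the derivative is minus that of a linear saddle, hence negative hyperbolic. Lemma 3 covers all other points.

Suspend $I(z)+H^\varepsilon(t,e^{-2\pi it}z)$ at level $R$. Near $I(z)=R$ the level is given by $I(z_0)=(R-I(z))/(1+\varepsilon Z)$, that is,
$$\pi|z|^2+\pi|z_0|^2+\frac\varepsilon2\,\frac{\operatorname{Im}(z^2\bar z_0^{\,2})}{|z|^2}=R .$$
This equation is smooth across $z_0=0$. We obtain closed $C^{3,\alpha}$ hypersurfaces $\Sigma_\varepsilon$ converging to $\Sigma_0$ in $C^2$. So $\Sigma_\varepsilon\in\mathcal H(4)$ for small $\varepsilon$.

The only closed characteristic not yet examined is the circle $z_0=0$. In the rotating normal coordinate $v=z_0\bar z/|z|$, its linearized flow has Hamiltonian $\frac\varepsilon2\operatorname{Im}\bar v^2$. So it is hyperbolic too. This proves Theorem A for $n=2$.

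For $n=2l$, let $H$ be the squared gauge function of $\Sigma_\varepsilon$. Let $\tilde H$ be a regularized maximum of $H$ and $\frac14+\mu|z|^2$, with $\mu>0$ small. Then $\tilde H$ is $C^{3,\alpha}$ on $\mathbb R^4$, has positive definite Hessian, and equals $H$ near $\{\tilde H\ge1\}$. Consider
$$\Sigma=\big\{\tilde H(z^{(1)})+\dots+\tilde H(z^{(l)})=l\big\}\subset(\mathbb R^4)^l .$$
On any closed characteristic, some component has $\tilde H\ge1$. That component covers a rescaled closed characteristic of $\Sigma_\varepsilon$. The monodromy is block diagonal, so it has an eigenvalue off the unit circle. ∎

## 5. Moving multipliers off the circle

Let $B(t)$ be a continuous $k$-periodic path of symmetric $2m\times2m$ matrices. Let $\Phi$ be the fundamental solution of $\dot u=JBu$, and let $M=\Phi(k)$ be the monodromy. The variation formula
$$\delta M=M\int_0^k\Phi^{-1}J\,\delta B\,\Phi\,dt\tag{10}$$
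shows that smooth perturbations supported in any given interval can move $M$ in every direction in $Sp(2m)$.

Let $\mathsf C$ denote complex conjugation on $\mathbb C^m$. Call $B$ *reversible* if $B(-t)=\mathsf CB(t)\mathsf C$. In that case
$$M=\mathsf CA^{-1}\mathsf CA,\qquad A=\Phi(k/2),$$
which is the real couple factorization of [FM]. Reversible perturbations can move $A$ in every direction.

Simple spectrum of $M$ is a dense condition, also among reversible paths. Indeed, the discriminant is analytic in $A$, and it is nonzero for a generic diagonal unitary $A$, where $M=A^2$. Simple spectrum excludes the eigenvalues $\pm1$, which always have even multiplicity.

**Lemma 4.** *Suppose $-1$ is an eigenvalue of $M$ of algebraic multiplicity two. An arbitrarily small smooth perturbation of $B$, reversible if $B$ is, moves this pair off the unit circle and leaves the other eigenvalues unchanged.*

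*Proof.* The generalized eigenspace $E$ is a symplectic plane. Without symmetry, perturb $M|_E$ to have trace less than $-2$.

In the reversible case, $\mathsf CM\mathsf C=M^{-1}$ and $\mathsf CA=A\mathsf CM$. So $\mathsf C$ preserves both $E$ and $AE$. In symplectic eigenbases of $\mathsf C$, write $A|_E=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. As in [FM, §3],
$$\operatorname{tr}M|_E=2(ad+bc)=4ad-2 .$$
Thus $ad=0$ and $bc=-1$, so $a$ and $d$ can be varied independently in $SL(2,\mathbb R)$. Make $ad<0$, keeping $A$ fixed on the symplectic complement $E^\omega$. ∎

**Lemma 5.** *Let $1\le d\le m$ and $\eta>0$, and suppose $1\notin\operatorname{spec}M$. There is a smooth family $S_s(t)$, $0\le s\le1$, of $k$-periodic symmetric matrices, reversible if $B$ is, such that:*

- *$S_0=0$ and $\|S_s(t)\|<d\pi/k+\eta$;*
- *the monodromy of $B+S_s$ never has the eigenvalue $1$;*
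- *for $s=1$ it has at least $2d$ eigenvalues off the unit circle.*

*Proof.* The conditions are open, so it suffices to find a continuous path in the sup norm and then smooth it. We show that if some eigenvalue lies on the circle, then a path of length less than $\pi/k+\eta/d$, avoiding the eigenvalue $1$, moves at least one more pair off the circle. At most $d$ such paths are needed.

First perturb slightly to make the spectrum simple. If no eigenvalue remains on the circle, we are done. Otherwise let $e^{i\vartheta}$, $0<\vartheta<\pi$, be the one with largest $\vartheta$, and let $v(t)=v_1(t)-iv_2(t)$ be a corresponding solution in the complexification.

Let $E_t$ be the oriented plane spanned by $v_1(t),v_2(t)$. Let $P_t$ be the orthogonal projection onto it, and $j_t$ its Euclidean quarter turn. Define a symmetric matrix $X(B)(t)$ by
$$\langle X(B)(t)u,u\rangle=\omega(u,j_tP_tu).$$
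Then $\|X(B)\|\le1$. The vector field $X$ is smooth on the open set $\mathcal O$ of paths whose monodromy has simple spectrum meeting the circle. If $B$ is reversible, then $\mathsf C$ maps $E_{-t}$ isometrically onto $E_t$ and reverses orientation, so $X(B)$ is reversible.

Follow the integral curve of $X$. Let $\lambda$ be an eigenvalue, and let $u_+(t),u_-(t)$ be solutions with multipliers $\lambda,\lambda^{-1}$. By (10), with complex bilinear pairings,
$$\frac{\lambda'}{\lambda}=\int_0^k\frac{\langle u_-,X(B)u_+\rangle}{\omega(u_-,u_+)}\,dt .$$
The quadratic form $X(B)(t)$ vanishes on $E_t^\omega$. So all eigenvalues other than $e^{\pm i\vartheta}$ stay constant. For $\lambda=e^{i\vartheta}$, use that $\omega|_{E_t}$ is a multiple of the Euclidean area form. This gives
$$\vartheta'=\int_0^k\frac{|v_1|^2+|v_2|^2}{2\,|v_1\wedge v_2|}\,dt\ \ge\ k .$$

Hence the maximal forward integral curve exists for time less than $\pi/k$. Since its speed is at most one, it converges. By maximality the limit lies outside $\mathcal O$, which forces $\vartheta\to\pi$. Now apply Lemma 4. ∎

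## 6. Proof of Theorem B

### 6.1. The cascade

Fix irrational numbers $\theta_1,\dots,\theta_m$. Call a $C^2$ Hamiltonian $h$ on $\mathbb C^m$ *admissible* if $h-\sum\theta_jI(z_j)$ has compact support and $h(-t,\bar z)=h(t,z)$. All its periodic orbits lie in any open ball about $0$ containing that support. We fix such a ball and perturb only inside it.

We regard periodic orbits as closed curves in $S^1\times\mathbb C^m$. An orbit is *symmetric* if it equals its mirror image under $(t,z)\mapsto(-t,\bar z)$.

Fix $1\le d\le m$. Call a periodic orbit *defective* if fewer than $2d$ of its multipliers lie off the unit circle. This is a closed condition, and it is unchanged by iteration. Consider the following condition on $h$.

> **(C)** We have $a<\mathsf Sh<b$ everywhere. For every $q\ge1$, we have $a+d/q<\mathsf Sh<b-d/q$ along every defective $q$-periodic orbit.

Condition (C) is $C^2$-open. For large $q$, the second inequality follows from the first by compactness. For each remaining $q$, the defective orbits of a nearby Hamiltonian lie near those of $h$.

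**Proposition 6.** *If a smooth admissible Hamiltonian satisfies (C), then there is an admissible $C^2$ Hamiltonian $h$ with $a\le\mathsf Sh\le b$ and no defective periodic orbit.*

*Proof.* Starting from the given Hamiltonian $h_0$, we construct smooth admissible $h_j$ that satisfy (C) and have no defective orbit of period less than $2^j$. Let $\Gamma_j$ be the compact union of all orbits of $h_j$ of period less than $2^j$. The difference $h_{j+1}-h_j$ will:

- be supported off $\Gamma_j$ and create no orbit of period less than $2^j$;
- have $C^2$ norm at most $C2^{-j}$;
- be as $C^1$-small as we wish.

*Step 1: finiteness.* Consider the defective orbits of period $k$, with $2^j\le k<2^{j+1}$. Their minimal period is $k$, and they form a compact set disjoint from $\Gamma_j$. We make them finite in number and free of the multiplier $1$.

If such an orbit $\gamma$ is not symmetric, it is disjoint from its mirror image. A bump function near a point of $\gamma$, added together with its mirror image, can then move $\gamma(k)$ in any direction while $\gamma(0)$ is held fixed.

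If $\gamma$ is symmetric, half of it is a chord from $\mathbb R^m$ at a time $t_0\in\{0,\frac12\}$ to $\mathbb R^m$ at time $t_0+k/2$. The interior of this chord is disjoint from its mirror image. Symmetrized bump functions can therefore move its endpoint in any direction. They can also fix the chord and vary its half-period matrix $A$ in any direction.

Apply Sard's theorem to a finite-dimensional family of these functions. This makes the symmetric chords near the defective set transverse, hence finite in number. Next vary their matrices $A$ to remove the multiplier $1$, which isolates them among all $k$-periodic orbits. The remaining defective orbits form a compact set of nonsymmetric orbits. A second application of Sard's theorem makes them nondegenerate, hence finite in number.

These perturbations are arbitrarily $C^\infty$-small and supported in a fixed compact set disjoint from $\Gamma_j$. So they preserve (C) and create no orbit of period less than $2^j$. Call the result $h$.

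*Step 2: the perturbation.* For each of the finitely many defective orbits $\gamma$, of period $k$, apply Lemma 5 to $B(t)=D_z^2h(t,\gamma(t))$. Use the reversible version, with time origin $t_0$, for symmetric orbits. Make mirror-image choices for mirror-image orbits. Add to $h$ the functions
$$g_\delta\big(t,\gamma(t)+v\big)=\tfrac12\langle S_{\beta(v)}(t)v,v\rangle,\qquad \beta(v)=\chi\Big(\frac{\log|v|}{\log\delta}\Big),$$
where $\chi$ rises from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. They are supported in the tubes $|v|\le\delta$. For small $\delta$ these tubes are disjoint from each other and from $\Gamma_j$. Call the sum $h^\delta$.

Since $|v||D\beta|+|v|^2|D^2\beta|=O(1/|\log\delta|)$, as $\delta\to0$ we have
$$\|g_\delta\|_{C^1}\to0,\qquad \nabla_zg_\delta=S_\beta v+o(|v|),\qquad D_z^2g_\delta=S_\beta+o(1).$$
The second derivatives involving $t$ are bounded by $(1+|\dot\gamma|)^2\|S_\beta\|+o(1)$. The speeds $|\dot\gamma|$ stay bounded throughout the induction. So $\|h^\delta-h\|_{C^2}\le C2^{-j}$ for small $\eta$ and $\delta$.

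*Step 3: for small $\delta$, the only orbit of $h^\delta$ of period less than $2k$ meeting the tube of $\gamma$ is $\gamma$ itself.*

Suppose otherwise. Along a sequence $\delta\to0$, such orbits converge to $\gamma$. So they have period $k$ and the form $\gamma+v_\delta$, with $v_\delta\ne0$ and
$$\dot v_\delta=J\big(B+S_{\beta(v_\delta)}\big)v_\delta+o(|v_\delta|).$$
Thus $\log|v_\delta|$ varies by a bounded amount over a period, and $\beta(v_\delta)$ varies by $o(1)$. A subsequence of $v_\delta/|v_\delta(0)|$ converges to a nonzero $k$-periodic solution of $\dot u=J(B+S_s)u$, for some $s$. This contradicts Lemma 5.

The orbits $\gamma$ are no longer defective. So $h^\delta$ has no defective orbit of period less than $2^{j+1}$, and no new orbit of period less than $2^j$.

*Step 4: (C) persists.* The change in $\mathsf Sh$ near $\gamma$ is at most $d/(2k)+\eta/(2\pi)+o(1)$. Choose $\eta$ smaller than the slack in (C). Then on a fixed neighbourhood of $\gamma$,
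$$a+\frac d{2k}<\mathsf Sh^\delta<b-\frac d{2k},\tag{11}$$
with slack independent of small $\delta$. This gives the first inequality of (C), and the second for all $q$ above some $Q$ independent of $\delta$.

Consider a defective orbit of period $q\le Q$. If it misses the tubes, it is an orbit of $h$ and satisfies (C). If it meets the tube of $\gamma$, then for small $\delta$ it stays in the neighbourhood where (11) holds. By Step 3 we have $q\ge2k$, so (11) implies (C). Put $h_{j+1}=h^\delta$.

*Step 5: the limit.* The $h_j$ converge in $C^2$. Fix $q$. Once $2^j>q$, the set $Y_q=\operatorname{Fix}\phi_{h_j}^q$ is independent of $j$, and so is the 2-jet of $h_j$ along its orbits.

On the points of the closed ball at distance at least $1/j$ from $Y_q$, the displacement of $\phi^q_{h_j}$ has a positive lower bound. Choose all later perturbations so $C^1$-small that half of this bound survives. This imposes finitely many conditions at each step.

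The limit then has exactly the same $q$-periodic orbits, with the same multipliers. None of them is defective. ∎

### 6.2. Starting the cascade in the plane

**Lemma 7.** *Let $m=1$, let $\theta$ be irrational, and let $\varepsilon>0$. There is an admissible $h$ with only hyperbolic periodic orbits such that*
$$1-\theta-\varepsilon\le\mathsf Sh\le1+\varepsilon\quad\text{if }\tfrac12<\theta<1,$$
$$1-\varepsilon\le\mathsf Sh\le2+\varepsilon\quad\text{if }1<\theta<2 .$$

*Proof.* First let $\frac12<\theta<1$. We verify (C) with $d=1$, $a=1-\theta-\varepsilon$ and $b=1+\varepsilon$.

Take a smooth double well $K_0$ on $\mathbb C$, even in both real coordinates and equal to $I$ outside a compact set. Its only critical points are to be a nondegenerate saddle at $0$ and minima at $\pm1$. Near the minima, let it equal $I(z\mp1)$ plus a constant.

For small $\eta>0$, let $K=\eta K_0$ on a *middle region*: a fixed large disc with two fixed small discs about $\pm1$ removed. Continue $K$ radially in the three remaining zones.

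- In the outer zone, let the rate $\nu$ increase outwards from $\eta$ until it becomes constant, equal to $\theta-\frac12$.
- In the small discs, let $\nu$ increase inwards from $\eta$ until it becomes constant, equal to $\frac14$.

We can arrange $|r\nu'|<\varepsilon/2$ and $\|\eta\,\mathsf SK_0\|<\varepsilon/2$. Up to an additive constant,
$$h(t,z)=\tfrac12I(z)+K(e^{-\pi it}z)$$
is admissible, and $\phi_h^1=-\phi_K^1$. Everywhere $\frac12-\frac\varepsilon2<\mathsf Sh<1+\frac\varepsilon2$. This gives (C) for $q\ge2/\varepsilon$.

Now let $q<2/\varepsilon$. In the radial zones, $\mathsf Sh$ is within $\varepsilon/2$ of $\tau=\frac12+\nu$. There it suffices to check
$$1-\theta\le\tau-1/q,\qquad \tau+1/q\le1 .\tag{12}$$

*Middle region.* Nonconstant periodic orbits of a Lipschitz vector field have periods bounded below [Y]. So for small $\eta$, the only $q$-periodic point here is $0$. It is negative hyperbolic.

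*Outer zone.* A $q$-periodic point has $\tau=p/q\in(\frac12,\theta]$ for an integer $p$. Then $p+1\le q$ and $2p\ge q+1$. Hence $\tau+1/q\le1$ and $\tau-1/q\ge1-\tau\ge1-\theta$.

*Small discs.* The two discs are exchanged, so $q$ is even. Away from the centres, $q\nu$ is a positive integer. So $1/q\le\nu\le\frac14$, and (12) follows. At the centres $\tau=\frac34$, and (12) holds for $q\ge4$.

The only exception is the orbit of the centres for $q=2$. It is symmetric and has monodromy $-\mathrm{Id}$. By Lemma 4, a $C^\infty$-small admissible perturbation makes it hyperbolic. No new 2-periodic points appear, since $0,\pm1$ are nondegenerate. For $q\ne2$, condition (C) persists by the openness argument above. Proposition 6 now applies.

Finally, let $h$ be the resulting Hamiltonian for $\theta'\in(\frac12,1)$. The Hamiltonians
$$I(z)+h(t,e^{-2\pi it}z)\qquad\text{and}\qquad 2I(z)-h(-t,e^{-4\pi it}z)$$
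have time-one maps $\phi_h^1$ and $(\phi_h^1)^{-1}$. They are admissible for $\theta=1+\theta'$ and $\theta=2-\theta'$ respectively, and they satisfy the stated bounds. ∎

### 6.3. Higher dimensions

**Lemma 8.** *Let $\theta_1,\dots,\theta_m\in[a,b]$ be irrational. Suppose that for each $j\le d$ there is a planar admissible Hamiltonian $\theta_jI+g_j$ with only hyperbolic periodic orbits and with $a\le\mathsf S(\theta_jI+g_j)\le b$. Then for every $\varepsilon>0$ there is an admissible $h$ on $\mathbb C^m$ with no defective orbit and with $a-\varepsilon\le\mathsf Sh\le b+\varepsilon$.*

*Proof.* Let $0\le\chi\le1$ be a compactly supported cutoff equal to $1$ near $0$. Put
$$h=\sum_j\theta_jI(z_j)+\chi(|z|/r)\sum_{j\le d}g_j(t,z_j).$$
Then $a-O(1/r)\le\mathsf Sh\le b+O(1/r)$.

Fix $Q>2d/\varepsilon$, and let $D$ be the diagonal unitary matrix with entries $e^{2\pi i\theta_j}$. We have $|\phi_h^q(z)-D^qz|\le Cq$, with $C$ independent of $r\ge1$. Since $D^q-\mathrm{Id}$ is invertible, the orbits of period at most $Q$ are bounded independently of $r$.

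For large $r$ these orbits lie where $\chi=1$. There the system is a product with $d$ hyperbolic factors, so they are not defective. A smooth admissible $C^2$-approximation of $h$ therefore satisfies (C) with the bounds $a-\varepsilon$ and $b+\varepsilon$. Apply Proposition 6. ∎

### 6.4. The hypersurfaces

Choose $1=\omega_1>\omega_2>\dots>\omega_n>\frac12$ with pairwise irrational ratios. Let $\hat z_i\in\mathbb C^{n-1}$ denote $z$ with its $i$-th coordinate omitted. For each $i$, Lemmas 7 and 8 give an admissible Hamiltonian
$$h_i=\sum_{j\ne i}\frac{\omega_j}{\omega_i}I(z_j)+g_i(t,\hat z_i)$$
with $\mathsf Sh_i>0$ and no defective orbit. For large $R$, define near the ellipsoid $\sum\omega_jI(z_j)=R$ the function
$$F=\sum_j\omega_jI(z_j)+\sum_i\omega_i\,g_i\big(\varphi(z_i),\hat z_i\big),$$
and let $\Sigma=\{F=R\}$. It is invariant under complex conjugation.

The added terms are supported in disjoint invariant tubes about the $n$ coordinate circles. In the $i$-th tube, $F$ is $\omega_i$ times the suspension of $h_i$. So $\Sigma\in\mathcal H(2n)$ by (2).

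Outside the tubes the flow is linear and at least two coordinates are nonzero, so there are no closed characteristics there. Taking $d=n-1$ proves part 1.

For part 2, take $d=1$ and $\omega_2,\dots,\omega_n\in(\frac12,\frac12+\varepsilon)$. For $i=1$, use $z_2$ as the hyperbolic factor in Lemma 8. This gives
$$\tfrac12-O(\varepsilon)\le\mathsf Sh_1\le1+O(\varepsilon).$$
For $i\ge2$, use $z_1$. This gives
$$1-O(\varepsilon)\le\mathsf Sh_i\le2+O(\varepsilon).$$
By (2), for large $R$ the eigenvalues of $D^2F/2\pi$ on $\Sigma$ lie in $[\frac12-O(\varepsilon),\,1+O(\varepsilon)]$.

It remains to pass to the homogeneous Hamiltonian $H=Rj_\Sigma^2$. At $x\in\Sigma$ we have $\nabla H=\mu\nabla F$, where $\mu=2R/\langle\nabla F,x\rangle=1+O(1/R)$. On $T_x\Sigma$ the Hessians satisfy $D^2H=\mu D^2F$. In the radial direction,
$$D^2H\,x=\nabla H,\qquad D^2F\,x=\nabla F+O(1),$$
and $|x|$ has order $\sqrt R$. Hence $D^2H=D^2F+O(R^{-1/2})$ on $\Sigma$.

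So $\Sigma$ is $\sqrt{2+O(\varepsilon)}$-pinched for large $R$, and it has no elliptic closed characteristic. ∎
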